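\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\ex}{ex}
\newcounter{tbox}
\newcommand{\sta}[1]{\par\medskip\refstepcounter{tbox}\noindent(\thetbox) \emph{#1}\par\medskip}

\title[Grids and walls in graphs of bounded degree]{Grids, walls and their line graphs in graphs of bounded degree: a polynomial bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How large must the treewidth of a graph of maximum degree $\Delta$ be to force the $k$-by-$k$ grid as an induced minor? Korhonen showed that $O(k^{10}+2^{\Delta^5})$ is enough. Hickingbotham, Illingworth, Micek and Walczak recently gave a bound that is polynomial in $\Delta$, with an exponent depending on $k$. We prove that $(k\Delta)^c$ is enough, where $c$ is an absolute constant. This answers a question of Bonnet, Hodor, Korhonen and Masa\v{r}\'ik. It follows that graphs of maximum degree $\Delta$ with no induced subdivision of a fixed wall, and no induced line graph of such a subdivision, have treewidth $O(\Delta^c)$.
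\end{abstract}

\maketitle

\section{Introduction}

Graphs are finite and have no loops or parallel edges, and logarithms are to base two. A \emph{tree decomposition} of a graph $G$ assigns a \emph{bag} $\beta(x)\subseteq V(G)$ to each node $x$ of a tree, so that the ends of each edge share a bag and the nodes whose bags contain a given vertex form a non-empty subtree. The \emph{treewidth} $\tw(G)$ is the least $w$ such that $G$ has a tree decomposition with bags of size at most $w+1$. We write $\Gamma_k$ for the $k$-by-$k$ square grid and $W_{k\times k}$ for the $k$-by-$k$ wall, or hexagonal grid. Robertson and Seymour \cite{RS} proved that large treewidth forces a large grid minor, and the dependence is known to be polynomial.

\begin{theorem}[Chekuri and Chuzhoy \cite{CC}]\label{thm:grid}
There is a constant $\gamma$ such that for every integer $r\geq2$, every graph of treewidth at least $r^\gamma$ has $\Gamma_r$ as a minor.
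\end{theorem}

An \emph{induced minor} of $G$ is a graph obtained from an induced subgraph of $G$ by contracting edges. Complete graphs show that Theorem~\ref{thm:grid} has no direct analogue for induced minors or induced subgraphs. Aboulker, Adler, Kim, Sintiari and Trotignon \cite{AAKST} conjectured that bounding the degree repairs this: large treewidth should then force an induced subdivision of $W_{k\times k}$ or the line graph of one. Two cases were settled in \cite{II}. (A \emph{$t$-theta} consists of two non-adjacent vertices joined by three internally disjoint paths of length at least $t$. We will not need the definition of a $t$-pyramid.)

\begin{theorem}[Abrishami, Chudnovsky, Dibek, Hajebi, Rz\k{a}\.zewski, Spirkl and Vu\v{s}kovi\'c \cite{II}]\label{thm:source}
Fix $k$, $t\geq2$ and a subcubic subdivided caterpillar $T$. In each of the following classes, treewidth is bounded by a function of the maximum degree:
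\begin{enumerate}[(i)]
\item graphs with no induced $t$-theta, $t$-pyramid, or line graph of a subdivision of $W_{k\times k}$;
\item graphs with no induced subdivision of $T$ and no induced line graph of a subdivision of $T$.
\end{enumerate}
\end{theorem}

The whole conjecture was then proved in the following form.

\begin{theorem}[Korhonen \cite{Kor}]\label{thm:kor}
There is a constant $C$ such that every graph of maximum degree at most $\Delta$ and treewidth at least $C(k^{10}+2^{\Delta^5})$ has $\Gamma_k$ as an induced minor.
\end{theorem}

This leaves the problem of the correct dependence on $\Delta$. Bonnet, Hodor, Korhonen and Masa\v{r}\'ik \cite{BHKM} obtained the bound $\Delta^{f(k,s)}$ for graphs that also have no $K_{s,s}$ subgraph, and asked four questions of increasing strength.

\begin{question}[Bonnet, Hodor, Korhonen and Masa\v{r}\'ik \cite{BHKM}]\label{q}
Let $G$ have maximum degree $\Delta$ and exclude an $h$-vertex planar graph as an induced minor. Is $\tw(G)$ at most $\Delta^{f(h)}$, for some function $f$? At most $f(h)\Delta^{h^{O(1)}}$? At most $f(h)\Delta^{O(1)}$? At most $f(h)\Delta$?
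\end{question}

The first was answered recently, and to our knowledge this is the best earlier bound in terms of $\Delta$.

\begin{theorem}[Hickingbotham, Illingworth, Micek and Walczak \cite{HIMW}]\label{thm:himw}
For every planar graph $H$ there is $c_H$ such that every graph $G$ with no induced minor isomorphic to $H$ has treewidth at most $\Delta(G)^{c_H}$.
\end{theorem}

Our main result is a bound that is polynomial in both parameters at once.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that for all integers $k,\Delta\geq2$, every graph of maximum degree at most $\Delta$ and treewidth at least $(k\Delta)^c$ has $\Gamma_k$ as an induced minor.
\end{theorem}

Every $h$-vertex planar graph is an induced minor of $\Gamma_{28h}$ \cite{Camp}. So Theorem~\ref{thm:main} answers the second and third parts of Question~\ref{q}, with a polynomial $f$. For induced subgraphs it gives the following.

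\begin{corollary}\label{cor}
For every $k$ there is $C_k$ such that every graph of maximum degree at most $\Delta$, where $\Delta\geq2$, and treewidth at least $C_k\Delta^c$ has an induced subgraph that is a subdivision of $W_{k\times k}$ or the line graph of one. In particular, both classes in Theorem~\ref{thm:source} have treewidth $O(\Delta^c)$, where $c$ does not depend on $k$, $t$ or $T$.
\end{corollary}

We do not settle the last part of Question~\ref{q}, and the exponent produced by our proof is very large. A linear bound would be optimal by a construction of Pohoata and Davies, and would follow from a conjecture of Gartland and Lokshtanov on dominated separators; see \cite{BHKM} for both.

Here is the idea of the proof. As in \cite{BHKM}, we pass to an induced subgraph of much smaller degree and then apply Theorem~\ref{thm:kor}. The proofs in \cite{Kor,BHKM,HIMW} lower the degree in rounds. Each round contracts a family of disjoint connected sets and divides the treewidth by their size. Overlapping sets need different rounds, so the losses multiply, and the number of rounds enters the exponent.

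We instead handle many overlapping neighborhoods together. Given many disjoint paths and a set $Y$ of vertices, we find a smaller family of disjoint paths on which every vertex of $Y$ has few neighbors outside $Y$. To do so we view the paths as a flow and round it by counting variables against equations, a method due to Beck and Fiala \cite{BF} and applied to routing in \cite{Karp}. A flow along long paths has too few variables for such a count. We create more by letting a crowded vertex of $Y$ pass flow between its neighbors. Finally, we transfer the result from paths to treewidth with a dichotomy of Reed and Wood \cite{RW}, which was adapted to induced subgraphs by Hickingbotham and Joret \cite{HJ}.

\subsection*{Structure of the paper}
Sections~\ref{sec:defs} and~\ref{sec:tools} collect notation and known results. Section~\ref{sec:color} constructs colorings with small monochromatic components. Section~\ref{sec:thin} contains the rounding argument, and Section~\ref{sec:tw} turns it into a statement about treewidth. Theorem~\ref{thm:main} and Corollary~\ref{cor} are proved in Section~\ref{sec:main}.

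\subsection{Definitions and notation}\label{sec:defs}
For $X\subseteq V(G)$, let $N[X]$ be the set of vertices at distance at most one from $X$, and let $N(X)=N[X]\setminus X$. We call $X$ \emph{connected} if $G[X]$ is. The graph $G^2$ has vertex set $V(G)$, and two vertices are adjacent in it when their distance in $G$ is one or two. Colorings need not be proper. A \emph{monochromatic component} is a component of the subgraph induced by a color class. For disjoint $A,B\subseteq V(G)$, an \emph{$(A,B)$-linkage} is a set of pairwise vertex-disjoint paths from $A$ to $B$, and its \emph{size} is the number of paths.

\subsection{Separators and treewidth}\label{sec:tools}
We use two more known results. The first is the case $H=\Gamma_k$ of \cite[Theorem 1.1]{KL}.

\begin{theorem}[Korhonen and Lokshtanov \cite{KL}]\label{thm:sep}
There is a constant $C$ such that if a connected graph $J$ with at least two vertices has no $\Gamma_k$ induced minor, then one can delete at most $Ck^5\sqrt{|E(J)|}$ vertices so that each remaining component has at most $\frac23|V(J)|$ vertices.
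\end{theorem}

\begin{theorem}[Ding and Oporowski \cite{DO}; see also \cite{ADOV}]\label{thm:two}
Let $w\geq3$ and $\Delta\geq1$. Every graph of treewidth at most $w$ and maximum degree at most $\Delta$ has a $2$-coloring whose monochromatic components have at most $24w\Delta$ vertices.
\end{theorem}

We also need a standard observation.

\begin{lemma}\label{lem:overlap}
Let $I$ be the intersection graph of a family of non-empty connected sets in $G$, where each vertex of $G$ lies in at most $p$ of the sets. Then $\tw(I)+1\leq p(\tw(G)+1)$.
\end{lemma}
\begin{proof}
In a tree decomposition of $G$, replace each bag by the members of the family that meet it.
\end{proof}

\section{Colorings with small components}\label{sec:color}

In this section we color a graph with boundedly many colors so that the monochromatic components are much smaller than the treewidth. Coloring by repeated removal of separators is an idea of Linial, Matou\v{s}ek, Sheffet and Tardos \cite{LMST}.

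\begin{lemma}\label{lem:color}
For every $\varepsilon\in(0,1)$ there are $t$ and $c_1$ with the following property. Let $k,\Delta\geq2$, and let $G$ be a graph with maximum degree at most $\Delta$, with no $\Gamma_k$ induced minor, and with treewidth $F\geq(k\Delta)^{c_1}$. Then $G^2$ has a $t$-coloring whose monochromatic components have at most $F^\varepsilon$ vertices.
\end{lemma}
\begin{proof}
We take $c_1$ sufficiently large in terms of $\varepsilon$.

\sta{\label{s:shrink}Let $X\subseteq V(G)$ with $|X|\leq F^2$. There is $X'\subseteq X$ with $|X'|\leq F^{-\varepsilon/3}|X|$ such that every component of $G^2[X\setminus X']$ has at most $F^\varepsilon$ vertices.}

Let $J=G[N[X]]$ and $n=|V(J)|\leq(\Delta+1)|X|$. We delete vertices from $J$ in rounds. In each round, apply Theorem~\ref{thm:sep} to every remaining component with more than $F^\varepsilon$ vertices. Such a component, with $n'$ vertices, loses at most $Ck^5\sqrt{\Delta n'}\leq Ck^5\sqrt\Delta\,F^{-\varepsilon/2}n'$ of them. After $O(\log F)$ rounds no such component is left. The set $Z$ of deleted vertices therefore has size $O(k^5\sqrt\Delta\,F^{-\varepsilon/2}n\log F)$.

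Let $X'=X\cap N[Z]$. Then $|X'|\leq(\Delta+1)|Z|\leq F^{-\varepsilon/3}|X|$, by the choice of $c_1$. Two vertices of $X\setminus X'$ at distance at most two in $G$ lie in the same component of $J\setminus Z$. This proves \eqref{s:shrink}.
\medskip

The graph $G^2$ has maximum degree at most $\Delta^2$. Its treewidth is less than $(F+1)(\Delta+1)$, as we see by replacing each bag of a tree decomposition of $G$ by its closed neighborhood. By Theorem~\ref{thm:two}, $G^2$ has a $2$-coloring whose monochromatic components have at most $F^2$ vertices. For each such component $X$, apply \eqref{s:shrink}, give the vertices of $X\setminus X'$ the second color $1$, repeat on $X'$ with second color $2$, and so on. After $\lfloor6/\varepsilon\rfloor+1$ steps nothing is left. Coloring each vertex by its pair of colors proves Lemma~\ref{lem:color}.
\end{proof}

\section{Thinning a linkage}\label{sec:thin}

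Throughout this section, $G$ is a graph of maximum degree at most $\Delta$, where $\Delta\geq2$, and $Y\subseteq V(G)$. We call the vertices of $Y$ \emph{hubs}. A linkage with vertex set $X$ is \emph{$(Y,D)$-thin} if every hub, whether or not it is in $X$, has at most $D$ neighbors in $X\setminus Y$. For positive integers $\Lambda$ and $D$, we say that $Y$ is \emph{$(\Lambda,D)$-thinnable} if the following holds for all disjoint $A,B\subseteq V(G)$ and all integers $w\geq1$: if there is an $(A,B)$-linkage of size $\Lambda w$, then there is a $(Y,D)$-thin $(A,B)$-linkage of size $w$.

We give two sufficient conditions for this. Both are proved by manipulating flows in which some vertices are temporarily excused from flow conservation.

\subsection{States}
Fix disjoint $A,B\subseteq V(G)$ and an integer $w_0\geq1$. Obtain $G^+$ from $G$ by adding a vertex $a$ with neighborhood $A$ and a vertex $b$ with neighborhood $B$. An \emph{arc} is a directed copy of an edge of $G^+$, with a \emph{value} in $(0,1]$. It is \emph{fractional} if its value is less than $1$.

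Consider a finite family of arcs, in which several arcs may lie on one edge. The \emph{load} $\ell(v)$ of a vertex $v$ is the total value of the arcs incident with $v$. Its \emph{excess} $\ex(v)$ is the total value entering $v$ minus the total value leaving $v$, except that we add $w_0$ if $v=a$ and subtract $w_0$ if $v=b$.

A \emph{state} consists of such a family and a set $H(u)\subseteq N(u)\cap Y$ for each $u\in V(G)\setminus Y$, such that:
\begin{itemize}
\item[(S1)] $\ex(a)=\ex(b)=0$, and $\ex(u)=0$ for every $u\in V(G)\setminus Y$ with $H(u)=\emptyset$;
\item[(S2)] for every hub $y$, we have $\ex(y)+\sum_{u:\,y\in H(u)}\ex(u)/|H(u)|=0$.
\end{itemize}
One should think of $u$ as sharing its excess equally among the hubs in $H(u)$. A vertex $u\in V(G)\setminus Y$ is \emph{live} if $\ell(u)>0$, and is a \emph{port} if it is live and $H(u)\neq\emptyset$. A hub is \emph{busy} if it belongs to $H(u)$ for some port $u$.

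An $(A,B)$-linkage of size $Mw_0$, where $M$ is a positive integer, gives an \emph{initial state}. Extend each path to a directed path from $a$ to $b$, give all its arcs value $1/M$, and let every $H(u)$ be empty. Every vertex of $G$ is then incident with at most two arcs and has load at most $2/M$.

We use three operations on states. The first two are as follows.
\begin{itemize}
\item \emph{Attaching.} If $H(u)=\emptyset$, replace $H(u)$ by any subset of $N(u)\cap Y$. The result is a state because $\ex(u)=0$.
\item \emph{Detaching $y$ from $u$.} Suppose that $y\in H(u)$ and $\ell(u)\leq1$, and let $j=|H(u)|$. Remove $y$ from $H(u)$. If $\ex(u)\neq0$, add an arc of value $|\ex(u)|/j$, directed from $u$ to $y$ if $\ex(u)>0$ and from $y$ to $u$ otherwise.
\end{itemize}
Detaching moves the share $\ex(u)/j$ from $u$ to $y$ and leaves the other shares unchanged, so the result is a state. Since $|\ex(u)|\leq\ell(u)$, it multiplies $\ell(u)$ by at most $(j+1)/j$. It changes no other load outside $Y$.

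The third operation, \emph{pushing}, is provided by the next lemma.

\begin{lemma}\label{lem:push}
Consider a state with $p$ ports, each of load less than $1$, and $z$ busy hubs. Let $\varphi_1,\dots,\varphi_q$ be linear combinations of loads. If $p>2(z+q)$, then we can change the values of the fractional arcs, deleting those that become zero, to obtain a state with fewer fractional arcs and the same values of $\varphi_1,\dots,\varphi_q$.
\end{lemma}
\begin{proof}
Let $R$ be the set of fractional arcs. Every port is incident with an arc of $R$. Let $V_0$ be the set of vertices of $G^+$ that are incident with an arc of $R$ and are neither ports nor busy hubs. By (S1) and (S2), every vertex in $V_0$ has excess zero. Since $w_0$ is an integer, each is incident with at least two arcs of $R$. Hence
\[|R|\geq |V_0|+p/2>|V_0|+z+q.\]
Take one variable for the change in value of each arc in $R$. Require that there be no change in $\ex(v)$ for $v\in V_0$, in the left side of (S2) for busy hubs, or in $\varphi_1,\dots,\varphi_q$. These are $|V_0|+z+q$ homogeneous linear equations, so they have a non-zero solution. Move in this direction until some arc of $R$ reaches value $0$ or $1$. The remaining conditions in (S1) and (S2) involve no arc of $R$, so they still hold.
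\end{proof}

None of the three operations makes a vertex live if it was not live before. Once the ports are gone, we recover a linkage.

\begin{lemma}\label{lem:finish}
Let $w_0=\mu w$, where $\mu,w$ are positive integers. Suppose that a state has no ports and that each vertex of $G$ is incident with at most $\mu$ arcs. Then there is an $(A,B)$-linkage of size $w$ whose vertices outside $Y$ are all live.
\end{lemma}
\begin{proof}
All excesses are zero, so the arcs form a flow of value $\mu w$ from $a$ to $b$. At most $\mu$ units pass through any vertex of $G$. So in the subgraph of $G$ induced by the vertices of positive load, no set of fewer than $w$ vertices meets all paths from $A$ to $B$. Apply Menger's theorem.
\end{proof}

\subsection{Hubs in small clusters}
Our first condition is the one used while the degree is large. The important feature is that the exponent in the bound on $\Lambda$ does not depend on $t$.

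\begin{lemma}\label{lem:cluster}
For every integer $t\geq1$ there is $C_t$ with the following property. Suppose that $Y$ is partitioned into parts of size at most $K$, where $K\geq1$, and that each vertex of $G$ has neighbors in at most $t$ parts. Then $Y$ is $(\Lambda,D)$-thinnable for some $\Lambda\leq C_t(K\Delta)^4$ and $D\leq C_t\log(K\Delta)$.
\end{lemma}
\begin{proof}
We may assume that $K$ is an integer. Put
\[n=K\Delta,\quad \sigma=2t+3,\quad \lambda=2^t,\quad g=\lfloor\log_\lambda n\rfloor+1,\quad M=4n2^{tg},\quad \mu=2+\Delta g.\]
Let $\Lambda=M\mu$ and $D=(g+2)\lambda\sigma$. Since $n<\lambda^g=2^{tg}\leq\lambda n$, these satisfy the required bounds. Given an $(A,B)$-linkage of size $\Lambda w$, take its initial state with $w_0=\mu w$.

For each part $U$, let $L_U=N(U)\setminus Y$. Then $|L_U|\leq n$, and each vertex lies in at most $t$ of these sets. Every part is initially \emph{open}. We maintain a family of disjoint \emph{stars}, initially empty. A star is a set of $\lambda\sigma$ vertices $u$ that all have $H(u)=\{y\}$ for the same hub $y$, called its \emph{center}. Vertices in no star have $H(u)=\emptyset$. The \emph{$U$-rank} of a vertex is the number of stars with center in $U$ that it has joined so far. Let $\delta(u)$ be the number of times a hub has been detached from $u$ so far, and put
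\[\varphi_U=\sum_{u\in L_U}2^{tg-\delta(u)}\,\ell(u).\]
While some part is open, perform the first of the following steps that applies.
\begin{enumerate}[(a)]
\item If some star has fewer than $\sigma$ live members, detach its center from all its members and discard the star.
\item If a hub $y$ in an open part $U$ has $\lambda\sigma$ live neighbors that are in no star and have equal $U$-rank, attach $y$ to these vertices, forming a new star.
\item If $L_U$ contains fewer than $\sigma$ ports for some open part $U$, \emph{close} $U$.
\item Push, preserving $\varphi_U$ for every open part $U$.
\end{enumerate}

\sta{\label{s:rank}No $U$-rank exceeds $g$. Consequently, $\delta(u)\leq tg$ for all $u$.}

Fix a part $U$ and a moment in the process. For $i\geq1$, let $n_i$ be the number of vertices of $U$-rank at least $i$. The stars in which these vertices attained rank $i$ partition them into sets of size $\lambda\sigma$. A member of a star can join a later star only if it is live when the first star is discarded, and this holds for fewer than $\sigma$ members. Hence $n_{i+1}\leq n_i/\lambda$, and so $n_{g+1}\leq n/\lambda^g<1$. This proves \eqref{s:rank}.

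\sta{\label{s:inv}At all times, $\varphi_U\leq1/2$ for every open part $U$, the center of every star lies in an open part, and the required step can be carried out.}

Initially $\varphi_U\leq n2^{tg}\cdot2/M=1/2$. Detaching at most doubles $\ell(u)$ and halves its coefficient, and no other step changes $\varphi_U$ while $U$ is open. When $U$ is closed, (a) does not apply, so a star with center in $U$ would put at least $\sigma$ ports in $L_U$. Thus there is no such star. By \eqref{s:rank}, all coefficients in $\varphi_U$ are at least $1$. So every port has load at most $1/2$, and detaching is permitted.

Now suppose that we reach (d), with $p$ ports, $z$ busy hubs and $q\geq1$ open parts. Since (a) does not apply, $\sigma z\leq p$. Since (c) does not apply, $\sigma q\leq tp$, and in particular $p>0$. Therefore $2(z+q)\leq2(t+1)p/\sigma<p$, and Lemma~\ref{lem:push} applies. This proves \eqref{s:inv}.
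\medskip

By \eqref{s:rank}, steps (a) and (b) occur finitely often, and clearly so does (c). Only (a) creates arcs, and (d) reduces the number of fractional arcs. So the process ends. At that point no part is open, and hence there are no stars and no ports.

Let $y$ be a hub in a part $U$, and consider the moment at which $U$ was closed. Then $y$ was adjacent to fewer than $\sigma$ ports. As (b) did not apply, it was adjacent to fewer than $\lambda\sigma$ other live vertices of each $U$-rank in $\{0,\dots,g\}$. So $y$ had at most $D$ live neighbors then, and the same holds at the end. Finally, by \eqref{s:rank}, at most $g$ arcs were created on each edge, so each vertex of $G$ is incident with at most $\mu$ arcs. Lemma~\ref{lem:finish} now gives the desired linkage. This proves Lemma~\ref{lem:cluster}.
\end{proof}

\subsection{Hubs of small degree}
Lemma~\ref{lem:cluster} will bring the degree down to the logarithm of the treewidth, which is still too large for Theorem~\ref{thm:kor}. Our second condition closes this gap.

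\begin{lemma}\label{lem:small}
Let $d\leq\Delta$ be a positive integer with $2^d\geq21\Delta^3$, and let $r=\lceil6\Delta/d\rceil$. Then every set $Y\subseteq V(G)$ is $(\Delta^{7r},4d)$-thinnable.
\end{lemma}
\begin{proof}
We first split the hubs into batches.

\sta{\label{s:batch}$Y$ can be partitioned into $r$ sets so that each vertex has at most $d$ neighbors in each set.}

Assign the hubs to the sets independently and uniformly at random. A given vertex fails with probability at most $r\binom{\Delta}{d}r^{-d}\leq r(e\Delta/(dr))^d\leq6\Delta2^{-d}$. This event is mutually independent of all but at most $\Delta^2$ of the other such events. Since $e\cdot6\Delta2^{-d}(\Delta^2+1)\leq1$, the Lov\'asz Local Lemma applies. This proves \eqref{s:batch}.

\sta{\label{s:one}Let $Y_0$ be one of these sets, and let $\mathcal P$ be an $(A,B)$-linkage of size $\Delta^7w$. There is an $(A,B)$-linkage of size $w$, with vertex set $X$, such that $X\setminus Y\subseteq V(\mathcal P)$ and each hub in $Y_0$ has at most $4d$ neighbors in $X\setminus Y$.}

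Let $M=4\Delta(d+1)$ and $\mu=\Delta+2$, so that $M\mu\leq12\Delta^3\leq\Delta^7$. Take the initial state given by $M\mu w$ paths of $\mathcal P$, with $w_0=\mu w$. Attach to each $u\in V(G)\setminus Y$ all of its neighbors in $Y_0$. Declare every $y\in Y_0$ \emph{open}, and put
\[\varphi_y=\sum_{u\in N(y)\setminus Y}(|H(u)|+1)\,\ell(u).\]
Initially $\varphi_y\leq1/2$. While some hub is open, do the following. If some open hub has at most $4d$ live neighbors, detach it from all its neighbors outside $Y$ and \emph{close} it. Otherwise, push, preserving $\varphi_y$ for all open $y$.

Detaching does not increase $(|H(u)|+1)\ell(u)$, so $\varphi_y\leq1/2$ as long as $y$ is open. Throughout, $H(u)$ is the set of open neighbors of $u$. Hence every port has load at most $1/2$. Suppose that we must push when there are $q\geq1$ open hubs. Each is adjacent to more than $4d$ ports, and each port is adjacent to at most $d$ of them. So there are more than $4q$ ports and at most $q$ busy hubs, and Lemma~\ref{lem:push} applies.

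The process ends, since each hub is closed only once and pushing reduces the number of fractional arcs. At the end there are no ports, each hub in $Y_0$ has at most $4d$ live neighbors, and every live vertex is in $V(\mathcal P)$. At most one arc was created on each edge, so Lemma~\ref{lem:finish} applies. This proves \eqref{s:one}.
\medskip

Apply \eqref{s:one} to the $r$ sets in turn. Each application only shrinks the part of the linkage outside $Y$, so the earlier conclusions are preserved. This proves Lemma~\ref{lem:small}.
\end{proof}

\section{From linkages to treewidth}\label{sec:tw}

In this section we show that if $Y$ is thinnable, then we can lower the degrees of the hubs while keeping the treewidth large. We will join certain connected sets by thin linkages, and the first lemma places these sets far apart.

\begin{lemma}\label{lem:far}
Let $G$ be a connected graph of maximum degree at most $\Delta$, where $\Delta\geq2$, and let $h,s$ be positive integers. If $X\subseteq V(G)$ and $|X|\geq34hs^2\Delta^6$, then $G$ has $h$ connected sets, pairwise at distance at least three, each containing at least $s$ vertices of $X$.
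\end{lemma}
\begin{proof}
Let $T$ be a tree in $G$ that contains $X$ and has as few vertices as possible, and root it. Repeatedly cut off a minimal rooted subtree (a vertex with all its remaining descendants) containing at least $s$ vertices of $X$. Each contains at most $\Delta s$ vertices of $X$. We thus obtain disjoint subtrees $T_1,\dots,T_p$ with $p\geq|X|/(2\Delta s)$.

\emph{Mark} the vertices of $X$, the vertices of degree at least three in $T$, and the root of each $T_i$. All leaves of $T$ are in $X$, so at most $3|X|$ vertices are marked.

\sta{\label{s:mark}If $i\neq j$, and $u\in V(T_i)$ and $v\in V(T_j)$ are at distance at most two in $G$, then $u$ is at distance at most two from a marked vertex.}

The path of $T$ from $u$ to $v$ contains the root of $T_i$ or of $T_j$, so we may assume that it has length at least three. Suppose that the two vertices following $u$ on it are unmarked. Deleting them splits $T$ into two trees, one containing $u$ and one containing $v$, which together contain $X$. These can be reconnected using at most one further vertex, contrary to the choice of $T$. This proves \eqref{s:mark}.
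\medskip

Form a graph on $\{1,\dots,p\}$ by joining $i$ and $j$ when $T_i$ and $T_j$ are at distance at most two. By \eqref{s:mark}, it has at most $3|X|(\Delta^2+1)\Delta^2\leq4|X|\Delta^4$ edges, so its average degree is at most $16s\Delta^5$. By Tur\'an's theorem, it has an independent set of size at least $p/(17s\Delta^5)\geq h$. This proves Lemma~\ref{lem:far}.
\end{proof}

The next proof follows the scheme of Reed and Wood \cite{RW}. Either two linkages meet so often that their union has large treewidth, or one can choose a path from each linkage so that the chosen paths avoid one another.

\begin{theorem}\label{thm:transfer}
There is a constant $c_2\geq1$ with the following property. Let $m,\Delta\geq2$ be integers, let $G$ have maximum degree at most $\Delta$, and let $Y\subseteq V(G)$ be $(\Lambda,D)$-thinnable. If $\tw(G)\geq(m\Lambda D\Delta)^{c_2}$, then $G$ has an induced subgraph $G'$ with $\tw(G')\geq m$ in which every vertex of $Y\cap V(G')$ has at most $2D+6$ neighbors outside $Y$.
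\end{theorem}
\begin{proof}
Let $W$ be a wall of treewidth at least $2m+1$ with $h=O(m^2)$ vertices. Put
\[w=4(D+1)m|E(W)|^2,\qquad s=\Lambda w,\qquad r=34hs^2\Delta^6.\]
Since $r$ is bounded by a polynomial in $m\Lambda D\Delta$, Theorem~\ref{thm:grid} lets us choose $c_2$ so that $G$ has a $\Gamma_r$ minor. Let $X$ consist of one vertex from each branch set in the first row.

Any two disjoint sets $A,B\subseteq X$ of size $s$ are joined by a linkage of size $s$. Indeed, a set of fewer than $s$ vertices avoids all branch sets of some column meeting $A$, of some column meeting $B$, and of some row, so Menger's theorem applies.

Apply Lemma~\ref{lem:far} in the component containing $X$. We obtain connected sets $B_i$, for $i\in V(W)$, each containing at least $s$ vertices of $X$, such that the sets $N[B_i]$ are pairwise disjoint. Since $Y$ is thinnable, for each edge $e=ij$ of $W$ there is a $(Y,D)$-thin $(B_i,B_j)$-linkage $\mathcal Q_e$ of size $w$. For a path $R$, let $R^+$ consist of $V(R)$ and all hubs with a neighbor in $V(R)\setminus Y$. This is a connected set.

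\sta{\label{s:pairs}We may assume that for all distinct $e,f\in E(W)$, at most $4(D+1)mw$ pairs $(R,S)\in\mathcal Q_e\times\mathcal Q_f$ satisfy $R^+\cap S^+\neq\emptyset$.}

Let $J=G[Y\cup V(\mathcal Q_e)\cup V(\mathcal Q_f)]$. In $J$, each hub has at most $2D$ neighbors outside $Y$. So we are done if $\tw(J)\geq m$; assume otherwise. The two linkages give $2w$ sets $R^+$, and each vertex of $J$ lies in at most $2D+2$ of them. By Lemma~\ref{lem:overlap}, their intersection graph has treewidth less than $(2D+2)m$. It therefore has at most $(2D+2)m\cdot2w$ edges. This proves \eqref{s:pairs}.
\medskip

Choose $R_e\in\mathcal Q_e$ independently and uniformly at random. By \eqref{s:pairs}, the expected number of pairs $\{e,f\}$ with $R_e^+\cap R_f^+\neq\emptyset$ is at most $\binom{|E(W)|}{2}\cdot4(D+1)m/w<1$. So we may fix a choice in which the sets $R_e^+$ are pairwise disjoint.

Let $P=\bigcup_eV(R_e)$ and $P^*=P\cup\bigcup_iB_i$. For $i\in V(W)$, the graph $G_i=G[N[B_i]\cap P^*]$ is connected. There are at most three edges $e$ of $W$ incident with $i$, and each of the corresponding paths $R_e$ has an end in $B_i$. Join one of these ends to the others by shortest paths of $G_i$, and let $C_i$ be the resulting connected set. Let $G'=G[P\cup\bigcup_iC_i]$.

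\sta{\label{s:wide}$\tw(G')\geq m$.}

The sets $V(R_e)$ are pairwise disjoint, and so are the sets $C_i$. The intersection graph of all these sets contains a subdivision of $W$ as a subgraph. Lemma~\ref{lem:overlap} gives $2m+2\leq2(\tw(G')+1)$. This proves \eqref{s:wide}.

\sta{\label{s:deg}Every $y\in Y\cap V(G')$ has at most $D+6$ neighbors in $V(G')\setminus Y$.}

The hub $y$ lies in at most one set $R_e^+$, so it has at most $D$ neighbors in $P\setminus Y$. Any neighbor of $y$ in $V(G')\setminus P$ lies in $C_i\setminus P\subseteq B_i$ for some $i$. Then $y\in N[B_i]$, which determines $i$ and shows that $y\in V(G_i)$. A vertex of $G_i$ has at most three neighbors on a shortest path of $G_i$, so $y$ has at most six neighbors in $C_i$. This proves \eqref{s:deg}.
\medskip

Now Theorem~\ref{thm:transfer} follows from \eqref{s:wide} and \eqref{s:deg}.
\end{proof}

\section{Grids, walls and line graphs of walls}\label{sec:main}

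We can now prove Theorem~\ref{thm:main}, which we restate.

\begin{theorem}\label{thm:restated}
There is an absolute constant $c$ such that for all integers $k,\Delta\geq2$, every graph of maximum degree at most $\Delta$ with no $\Gamma_k$ induced minor has treewidth less than $(k\Delta)^c$.
\end{theorem}
\begin{proof}
Suppose not. Then for each positive integer $j$ there are $k,\Delta\geq2$ and a graph $G$, all depending on $j$, such that $G$ has maximum degree at most $\Delta$, no $\Gamma_k$ induced minor, and treewidth $F\geq(k\Delta)^j$. Asymptotic notation refers to $j\to\infty$, and we take $j$ large. Thus $F\to\infty$ and $k\Delta=F^{o(1)}$. Call an induced subgraph of $G$ \emph{wide} if its treewidth is $F^{\Omega(1)}$.

By Lemma~\ref{lem:color} with $\varepsilon=1/2$, the graph $G$ has a coloring with classes $Y_1,\dots,Y_\tau$ whose monochromatic components have at most $\sqrt F$ vertices. Here $\tau$ is an absolute constant. We first deal with the edges inside the classes, using Korhonen's contraction argument \cite{Kor} in the form given in \cite{BHKM}.

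\sta{\label{s:own}$G$ has a wide induced subgraph in which every vertex has at most three neighbors of its own color.}

Contract each monochromatic component to a vertex. The resulting graph has treewidth at least $\sqrt F-1$, since expanding the components multiplies bag sizes by at most $\sqrt F$. By Theorem~\ref{thm:grid}, it has a subgraph $W$ that is a subdivided wall of treewidth $F^{\Omega(1)}$. Represent each edge of $W$ by an edge of $G$. In each component corresponding to a vertex of $W$, keep a minimal connected set containing the at most three ends of these edges that lie in the component. Delete all other vertices.

The remaining graph has $W$ as a minor. If a vertex $v$ had four neighbors in its own kept set, then shortest paths within that set from $v$ to the three or fewer ends would miss one of these neighbors, contrary to minimality. This proves \eqref{s:own}.

\sta{\label{s:log}Let $1\leq i\leq\tau$. Every wide induced subgraph $G'$ has a wide induced subgraph in which each vertex of $Y_i$ has $O(\log F)$ neighbors outside $Y_i$.}

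Let $F'=\tw(G')$ and $\varepsilon=1/(6c_2)$. Apply Lemma~\ref{lem:color} to $G'$ to obtain a $t$-coloring of $(G')^2$, where $t$ is an absolute constant. Its monochromatic components partition $Y=Y_i\cap V(G')$ into parts of size at most $(F')^\varepsilon$. The neighborhood of a vertex of $G'$ is a clique in $(G')^2$, so it meets at most $t$ parts. By Lemma~\ref{lem:cluster}, $Y$ is $(\Lambda,D)$-thinnable in $G'$, with $\Lambda\leq(F')^{4\varepsilon+o(1)}$ and $D=O(\log F)$. For $m=\lfloor(F')^\varepsilon\rfloor$ we have
\[(m\Lambda D\Delta)^{c_2}\leq(F')^{5/6+o(1)}\leq F'.\]
So Theorem~\ref{thm:transfer} applies. This proves \eqref{s:log}.
\medskip

Apply \eqref{s:own}, and then \eqref{s:log} once for each $i$. As $\tau$ is constant, we obtain a wide induced subgraph $G_1$ of maximum degree at most some integer $\Delta_1=\Theta(\log F)$. Let $d=\lceil(\log F)^{1/6}\rceil$.

\sta{\label{s:root}Let $1\leq i\leq\tau$. Every wide induced subgraph $G'$ of $G_1$ has a wide induced subgraph in which each vertex of $Y_i$ has at most $8d+6$ neighbors outside $Y_i$.}

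We have $d\leq\Delta_1$ and $2^d\geq21\Delta_1^3$. By Lemma~\ref{lem:small}, the set $Y_i\cap V(G')$ is $(\Lambda,4d)$-thinnable in $G'$, where
\[\Lambda=\Delta_1^{7\lceil6\Delta_1/d\rceil}=2^{O((\log F)^{5/6}\log\log F)}=F^{o(1)}.\]
Apply Theorem~\ref{thm:transfer} with $m=\lfloor\tw(G')^{1/(2c_2)}\rfloor$. This proves \eqref{s:root}.
\medskip

Applying \eqref{s:root} once for each $i$ gives a wide induced subgraph $G_2$ of maximum degree at most $8d+9$. But $G_2$ has no $\Gamma_k$ induced minor, so Theorem~\ref{thm:kor} gives
\[\tw(G_2)=O\bigl(k^{10}+2^{(8d+9)^5}\bigr)=F^{o(1)}+2^{O((\log F)^{5/6})}=F^{o(1)},\]
a contradiction. This proves Theorem~\ref{thm:restated}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For every $k$ there is $k'\geq2$ such that every graph with a $\Gamma_{k'}$ induced minor has an induced subgraph that is a subdivision of $W_{k\times k}$ or the line graph of one. This follows from \cite{AAKST}, as explained in \cite{Kor}. The first assertion is then Theorem~\ref{thm:main} with $C_k=(k')^c$.

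For the second, fix $k$, $t$ and $T$, and take a sufficiently large wall. Each of its subdivisions contains an induced $t$-theta and an induced subdivision of $T$. The line graph of each of its subdivisions contains, as induced subgraphs, the line graph of a subdivision of $W_{k\times k}$ and the line graph of a subdivision of $T$. So neither outcome of the first assertion, applied to this wall, can occur in either class of Theorem~\ref{thm:source}.
\end{proof}

\end{document}
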